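\documentclass{amsart}

\usepackage{amsmath, amssymb, hyperref}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\Qpb}{\overline{\Q}_p}
\newcommand{\Zpb}{\overline{\Z}_p}
\newcommand{\Fpb}{\overline{\FF}_p}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
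\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Res}{Res}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{maintheorem}{Theorem}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Weak Leopoldt for $\PGL_n$-extensions]{The weak Leopoldt conjecture for $\PGL_n$-extensions of generic weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\pi$ be a regular algebraic, conjugate self-dual, cuspidal automorphic representation of $\GL_n$ over a CM field, $n \ge 3$, whose $p$-adic Galois representation is strongly irreducible. We prove the weak Leopoldt conjecture for the extension cut out by the associated projective representation, whenever the weight of $\pi$ avoids finitely many hyperplanes determined by the field, $n$, $p$ and the level. These extensions have semisimple Galois group and contain no $\Z_p$-extension. It follows that the Leopoldt defects of their layers are bounded by a power less than one of the degree. The proof places the forms of all weights in one Banach module, and uses rings of $p$-adic differential operators to show that it is enough to control a single symmetric power, the same for every weight.
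\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}

This paper establishes the weak Leopoldt conjecture for a class of $p$-adic Lie extensions with semisimple Galois groups of arbitrarily large rank. Recall that a number field $K$ has $r_2(K) + 1 + \delta(K)$ independent $\Z_p$-extensions, where $\delta(K) \ge 0$ is the Leopoldt defect. Let $S$ be a finite set of places containing those above $p$ and $\infty$, and $K_S$ the maximal extension of $K$ unramified outside $S$. Leopoldt's conjecture $\delta(K) = 0$ is equivalent to the vanishing of $H^2(\Gal(K_S/K), \Q_p/\Z_p)$. The \emph{weak Leopoldt conjecture} for a $p$-adic Lie extension $K_\infty \subseteq K_S$ is the assertion obtained in the limit,
\[ H^2(\Gal(K_S/K_\infty), \Q_p/\Z_p) = 0. \]
It is the basic hypothesis in the structure theory of Iwasawa modules over $K_\infty$ \cite{nqd, jannsen, venjakob}. By a theorem of Iwasawa it holds if $K_\infty$ contains the cyclotomic $\Z_p$-extension \cite[\S 10.3]{nsw}. Otherwise it is open in general.

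Let $F$ be an imaginary CM field, and $\pi$ a regular algebraic, conjugate self-dual, cuspidal automorphic representation of $\GL_n(\A_F)$. Fixing an isomorphism $\Qpb \cong \C$, we obtain a representation $\rho_\pi : G_F \to \GL_n(\Qpb)$. We write $F_\pi$ for the extension of $F$ cut out by the induced homomorphism to $\PGL_n(\Qpb)$. For each embedding $\tau : F \to \Qpb$, the weight of $\pi$ determines the Hodge--Tate numbers $h_{\tau,1} > \dots > h_{\tau,n}$ of $\rho_\pi$. We call the weight \emph{$M$-generic} if
\[ m_1 h_{\tau,1} + \dots + m_n h_{\tau,n} \ne 0 \]
for all $\tau$ and all non-zero $(m_i) \in \Z^n$ with $\sum m_i = 0$ and $|m_i| \le M$. We call $\rho_\pi$ \emph{strongly irreducible} if it is irreducible on every open subgroup. This holds, for example, if $\pi$ is a twist of the Steinberg representation at some place not dividing $p$.

\begin{maintheorem}
Fix $F$, an integer $n \ge 3$, a prime $p$ and a non-zero ideal $\n$ of $\OO_F$. There is an integer $M$ with the following property. Suppose that $\pi$ has a non-zero vector fixed by the principal congruence subgroup of level $\n$, that its weight is $M$-generic, and that $\rho_\pi$ is strongly irreducible. Then the weak Leopoldt conjecture holds for $F_\pi$.
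\end{maintheorem}

The group $\Gal(F_\pi/F)$ is Zariski dense in $\PGL_n$, and is a semisimple $p$-adic Lie group of some dimension $d \ge n^2 - 1$. So $F_\pi$ contains no $\Z_p$-extension of any number field. If $F_k$ are the layers cut out by the $p^k$-th powers of a uniform open subgroup, we deduce that
\[ \delta(F_k) = O\big( [F_k : \Q]^{1 - 1/d} \big). \]
There is no hypothesis on the prime $p$, on the residual representation, or on the slopes of $\pi$ at $p$. The excluded weights lie in a finite union of hyperplanes, and so have density zero. We prove nothing for those weights, and our constant $M$ is not effective.

The proof starts from Thorne's theorem on the vanishing of adjoint Selmer groups. Together with potential automorphy, it shows that a certain $H^2$ with coefficients in $\End(\Sym^J \rho_\pi)$ vanishes whenever $\Sym^J \rho_\pi$ has distinct Hodge--Tate numbers. Vanishing for all $J$ would give the conjecture. But for $n \ge 3$ and any given $\pi$, only finitely many symmetric powers have distinct Hodge--Tate numbers. We therefore have to choose $J$ \emph{before} choosing the weight.

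This is done in two steps. In \S \ref{sect:local} we prove a criterion for an Iwasawa module to be torsion which uses only polynomial functions of one degree $J$. The degree is uniform over all representations that are trivial modulo $p^3$ on a fixed open subgroup, whatever their coefficient fields. In \S \ref{sect:global} we show that the $\rho_\pi$ of fixed level and arbitrary weight satisfy such a congruence, by embedding all their weights in one Banach module of analytic functions, and we deduce the theorem. Examples are given in \S \ref{sect:examples}.

\subsection{Relation to other work}

The general bounds for the Leopoldt defect come from transcendence theory and are linear in the degree: Waldschmidt \cite{waldschmidt} showed that $\delta(K)$ is at most half the unit rank. Outside the cyclotomic setting, the weak Leopoldt conjecture can be deduced from hypotheses modulo $p$. One such hypothesis is the vanishing of $H^2(\Gal(K_S/K), \FF_p)$ when $K_\infty/K$ is pro-$p$; another is the vanishing of a $\mu$-invariant (see \cite{kleine}). For $\Z_p^d$-extensions it also follows from Leopoldt's conjecture for the base. That argument does not extend to semisimple groups, as Balister and Howson observed \cite{balister-howson}. We know of no earlier unconditional result for the fields $F_\pi$ of the theorem. A different link between automorphy lifting and Leopoldt's conjecture was found by Khare and Thorne \cite{khare-thorne}.

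The study of Iwasawa modules through $p$-adically completed enveloping algebras and rings of differential operators is due to Ardakov and Wadsley \cite{ardakov-wadsley}. Fu \cite{fu} used it to bound the multiplicities of algebraic representations in torsion modules. The closest work in Galois cohomology is that of Zehavi \cite{zehavi}, who starts from a module known to be torsion over the division tower of an abelian variety. He deduces bounds for $H^2$ of algebraic representations, for all but finitely many central characters. Our argument runs in the other direction, and concerns one prescribed central character. The use of a family of algebraic representations to detect elements of an Iwasawa algebra resembles the notion of capture in \cite{cdp}. What \S \ref{sect:local} adds to these ideas is uniformity as the homomorphism to the algebraic group varies.

On the automorphic side we use forms on a definite group with values in a Banach module, as in Chenevier \cite{chenevier} and Loeffler \cite{loeffler}. The observation that Hecke operators away from $p$ act analytically on such modules is due to Pan \cite{pan}, and lemma \ref{lemma:finite-ring} is a form of it. The deep arithmetic inputs are the potential automorphy theorem of Patrikis and Taylor \cite{patrikis-taylor}, and Thorne's theorem \cite{thorne}, which builds on \cite{newton-thorne}.

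\section{Families of representations on polynomial functions}
\label{sect:local}

Let $\ord$ be the valuation on $\Qpb$ with $\ord p = 1$. The valuation of a vector or matrix is the least valuation of an entry, and for $r \in \Q$ we write $x \equiv y \bmod p^r$ if $\ord(x-y) \ge r$. The letter $E$ denotes a finite extension of $\Q_p$, which may be enlarged as needed.

Throughout this section $Z$ is a closed subscheme of the affine space $\A^N$ over $\Z_p$. We assume that $Z$ is smooth over $\Z_p$, and that $Z_{\Fpb}$ is irreducible and contained in no linear hyperplane. We also fix a topologically finitely generated profinite group $\Gamma$, and put $\Omega = \Z_p[[\Gamma]]$.

A \emph{$Z$-representation} is a continuous homomorphism $\sigma : \Gamma \to \GL_N(\OO_E)$, for some $E$, whose image preserves $Z_{\OO_E}$. We write $\cP_J(\sigma)$ for the space of functions on $Z_E$ given by polynomials of degree at most $J$. It is a left $\Omega$-module, with $(\gamma f)(y) = f(\sigma(\gamma)^{-1} y)$.

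\subsection{Differential operators}

By the Jacobian criterion, there are coordinate functions $t_1, \dots, t_e$ on $\A^N$, and an affine open $Z' \subseteq Z$ meeting the special fibre, such that $t : Z' \to \A^e$ is \'etale. Let $\cB$ be the $p$-adic completion of the coordinate ring of $Z'$. It is the completion of a free $\Z_p$-module, and it carries commuting derivations $\partial_i = \partial/\partial t_i$.

Until the end of \S \ref{ssect:interpolation} we fix rational numbers $a, b, s$ with
\begin{equation}\label{eq:abs}
 2 \le a < s + \tfrac{1}{p-1} < b.
\end{equation}
In particular $s > 0$. Let $E_0/\Q_p$ be a finite extension containing elements $p^b$ and $\varpi$ of valuations $b$ and $s$. All fields $E$ are taken to contain $E_0$. By a \emph{coefficient ring} we mean a $p$-torsion-free quotient $R$ of some ring $\OO_{E_0}\langle X_1, \dots, X_k \rangle$ of restricted power series. For instance, $\OO_E$ is a coefficient ring. We put $\cB_R = \cB\, \widehat\otimes_{\Z_p} R$.

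\begin{definition}
Let $D_i = \varpi \partial_i$. We define $\cA_R$ to be the ring of series
\[ \sum_{I \in \Z_{\ge 0}^e} a_I D^I, \qquad a_I \in \cB_R, \quad a_I \to 0, \]
multiplied according to the Leibniz rule. It acts on $\cB_R$ and on $\cB_R[1/p]$.
\end{definition}

\begin{proposition}\label{prop:ring}
\begin{enumerate}
\item The ring $\cA_R$ is left and right Noetherian.
\item An element of $\cA_R$ which kills every monomial in the $t_i$ is zero.
\item The ring $\cA_{\OO_E}$ is a domain.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $[D_i, f] = \varpi\, \partial_i f$, the ring $\cA_R/\varpi$ is the commutative polynomial ring $(\cB_R/\varpi)[D_1, \dots, D_e]$, which is Noetherian. As $\cA_R$ is $\varpi$-adically complete, (1) follows. For (2), if $I$ has least total degree among the indices with $a_I \ne 0$, then the operator sends $t^I$ to $I!\,\varpi^{|I|} a_I \ne 0$. For (3), the reduction of $\cA_{\OO_E}$ modulo the maximal ideal of $\OO_E$ is a polynomial ring over the coordinate ring of an integral scheme. So it is a domain, and hence so is $\cA_{\OO_E}$, being separated and $p$-torsion-free.
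\end{proof}

\subsection{Action of the Iwasawa algebra}

Let $g \in 1 + p^b M_N(R)$, and put $u_i = t_i \circ g^{-1} - t_i \in p^b \cB_R$. We define
\[ \theta(g) = \sum_I \frac{u^I}{I!\, \varpi^{|I|}} D^I. \]
The $I$-th coefficient is divisible by an element of $\OO_{E_0}$ of valuation at least $|I|(b - s - \frac{1}{p-1})$. By \eqref{eq:abs}, $\theta(g)$ lies in $\cA_R$, and it depends continuously on $g$ for the $p$-adic topologies.

\begin{lemma}\label{lemma:taylor}
If $R = \OO_E$ and $g$ preserves $Z_{\OO_E}$, then $\theta(g) f = f \circ g^{-1}$ for all $f \in \cB_{\OO_E}$.
\end{lemma}

\begin{proof}
The right-hand side makes sense because $g$ acts trivially on the special fibre. Both sides define continuous $\OO_E$-algebra endomorphisms of $\cB_{\OO_E}$, which are the identity modulo the maximal ideal of $\OO_E$. They agree on the $t_i$, so they are equal because $t$ is \'etale.
\end{proof}

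Let $\Gamma'$ be an open normal subgroup of $\Gamma$, and $\Omega' = \Z_p[[\Gamma']]$. Suppose that $\sigma$ is a $Z$-representation with $\sigma(\Gamma') \equiv 1 \bmod p^b$. By the lemma and proposition \ref{prop:ring}(2), $\theta$ is a homomorphism on $\sigma(\Gamma')$. By continuity it extends to a ring homomorphism $\Z_p[[\sigma(\Gamma')]] \to \cA_{\OO_E}$.

\begin{proposition}\label{prop:faithful}
The homomorphism $\Z_p[[\sigma(\Gamma')]] \to \cA_{\OO_E}$ is injective.
\end{proposition}

\begin{proof}
Only finitely many linear hyperplanes are defined over the residue field of $E$. By our assumption on $Z$, some point of $Z'(\Fpb)$ lies on none of them. Lift it to $z \in Z'(\OO_{E'})$ for a finite extension $E'/E$. The coordinates of $z$ are then linearly independent over $E$, so the map $g \mapsto g^{-1} z$ is injective on $\GL_N(E)$.

Suppose that the measure $\mu$ on $\sigma(\Gamma')$ maps to zero. Then $\int f(g^{-1} z)\, d\mu(g) = 0$ for every polynomial $f$ over $E'$. The functions $g \mapsto f(g^{-1} z)$ form an $E'$-algebra separating the points of $\sigma(\Gamma')$. By Kaplansky's version of the Stone--Weierstrass theorem \cite{kaplansky} they are dense in the continuous functions. Hence $\mu = 0$.
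\end{proof}

\subsection{Independence of translates}

In the application we shall have information about the cohomology of $\Gamma$ only, and none about $\Gamma'$. So the elements outside $\Gamma'$ have to be taken into account as well.

\begin{definition}
A $Z$-representation $\sigma$ has \emph{type $(a, b, \Gamma')$} if $\ord(\sigma(\gamma) - 1) \ge b$ for all $\gamma \in \Gamma'$, and $\ord(\sigma(\gamma) - 1) \le a$ for all $\gamma \notin \Gamma'$.
\end{definition}

Let $\gamma_1 = 1, \gamma_2, \dots, \gamma_k$ be representatives for $\Gamma/\Gamma'$.

\begin{proposition}\label{prop:independence}
Suppose $\sigma$ has type $(a, b, \Gamma')$. If $P_1, \dots, P_k \in \cA_{\OO_E}$ and $P_1 \ne 0$, then there is a monomial $f$ in the coordinates of $\A^N$ such that
\[ \sum_{i=1}^k P_i \big( f \circ \sigma(\gamma_i) \big) \ne 0 \quad \text{in } \cB_{\OO_E}. \]
\end{proposition}

\begin{proof}
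By linearity it is enough to find a polynomial $f$ with this property, and we may enlarge $E$. For $i \ne j$ put
\[ v_{ij} = \ord\big(\sigma(\gamma_i) - \sigma(\gamma_j)\big) = \ord\big(\sigma(\gamma_i^{-1}\gamma_j) - 1\big) \le a. \]
This number depends only on the class of $\gamma_i^{-1} \gamma_j$ in $\Gamma/\Gamma'$, so $\sum_{j \ne i} v_{ij}$ is independent of $i$.

Choose a monomial $f_0$ with $P_1 f_0 \ne 0$. Next choose $z \in Z'(\OO_E)$ such that $(P_1 f_0)(z) \ne 0$, and such that the points $z_i = \sigma(\gamma_i) z$ satisfy $\ord(z_i - z_j) = v_{ij}$. This is possible: since $Z_{\Fpb}$ lies in no linear hyperplane, each condition holds when the reduction of $z$ lies in a suitable non-empty open subset of the irreducible variety $Z'_{\Fpb}$. Finally, choose a linear form $\ell$ over $\OO_E$ with $\ord(\ell(z_i) - \ell(z_j)) = v_{ij}$ for all $i \ne j$, and put
\[ L = \prod_{j \ne 1} \frac{\ell - \ell(z_j)}{\ell(z_1) - \ell(z_j)}. \]

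Fix a rational number $r$ with $a < r < s + \frac{1}{p-1}$, and let
\[ B = \{ y \in Z(\Zpb) : y \equiv z \bmod p^r \}. \]
On $B$ each factor of $L$ is congruent to $1$ modulo $p^{r-a}$. On $\sigma(\gamma_i) B$, for $i \ne 1$, we have
\[ \ord L \ \ge\ r + \sum_{j \ne 1, i} v_{ij} - \sum_{j \ne 1} v_{1j} \ =\ r - v_{i1} \ \ge\ r - a. \]
Put $f_\nu = f_0 L^{p^\nu}$ for $\nu \ge 1$. As $\nu \to \infty$, the functions $f_\nu \circ \sigma(\gamma_i)$ converge uniformly on $B$, to $f_0$ if $i = 1$ and to $0$ otherwise.

The map $t$ identifies $B$ with a closed polydisc of radius $p^{-r}$. So for $\phi \in \cB_{\OO_E}[1/p]$ Cauchy's estimate gives
\[ \ord\, (D^I \phi)(z) \ \ge\ \ord(I!) + (s - r)|I| + \inf_{y \in B} \ord \phi(y). \]
Since $\ord(I!) = |I|/(p-1) + O(\log |I|)$, the quantity $\ord(I!) + (s-r)|I|$ is bounded below. Hence each functional $\phi \mapsto (P_i \phi)(z)$ is continuous for uniform convergence on $B$. It follows that $\sum_i P_i(f_\nu \circ \sigma(\gamma_i))(z)$ tends to $(P_1 f_0)(z) \ne 0$, and we may take $f = f_\nu$ for large $\nu$.
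\end{proof}

\subsection{Interpolation}
\label{ssect:interpolation}

We now put a sequence of $Z$-representations into a single family. The degrees of their coefficient fields may be unbounded, so compactness is not available. We use the Noetherian property instead.

\begin{proposition}\label{prop:family}
Let $\cN$ be an infinite set. For $m \in \cN$, let $\sigma_m$ be a $Z$-representation over $E_m$ with $\sigma_m(\Gamma') \equiv 1 \bmod p^b$. After replacing $\cN$ by an infinite subset, there are a coefficient ring $R$, $\OO_{E_0}$-algebra homomorphisms $R \to \OO_{E_m}$ (written $x \mapsto x_m$), and a continuous homomorphism $\sigma : \Gamma \to \GL_N(R)$ such that:
\begin{enumerate}
\item $\sigma$ specialises to $\sigma_m$ for each $m$, and $\sigma(\Gamma') \subseteq 1 + p^b M_N(R)$;
\item if $x$ is a non-zero element of $R$, $\cB_R$ or $\cA_R$, then $x_m \ne 0$ for all but finitely many $m$;
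\item $\cA_R$ is a domain, and $\theta \circ \sigma$ extends to a ring homomorphism $\Omega' \to \cA_R$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Phi$ be a dense finitely generated subgroup of $\Gamma$. Then $\Phi' = \Phi \cap \Gamma'$ is finitely generated and dense in $\Gamma'$. Consider the entries of the matrices $(\sigma_m(\gamma)^{\pm 1})_m$, for $\gamma$ in a finite generating set of $\Phi$, and the entries of $(p^{-b}(\sigma_m(\gamma) - 1))_m$, for $\gamma$ in a finite generating set of $\Phi'$. These finitely many elements define a homomorphism
\[ \OO_{E_0}\langle X_1, \dots, X_l \rangle \to \prod_{m \in \cN} \OO_{E_m}. \]
The source is Noetherian, so we may replace $\cN$ by an infinite subset for which the kernel is maximal. Let $R$ be the image. A non-zero element of $R$ has only finitely many zero coordinates, since otherwise we could enlarge the kernel further. As $\cB_R$ and $\cA_R$ are completions of free $R$-modules, compatibly with specialisation, this proves (2).

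By construction we have a homomorphism $\sigma : \Phi \to \GL_N(R)$ sending $\Phi'$ into $1 + p^b M_N(R)$. The image of $\Phi'$ in $\GL_N(R/p^j)$ is a finitely generated nilpotent group of finite exponent, and so is finite. Thus $\sigma$ extends continuously to the profinite completion $\widehat\Phi$. By density, the $m$-th specialisation of this extension is the composite of $\sigma_m$ with the surjection $\widehat\Phi \to \Gamma$. Since $R$ embeds in $\prod \OO_{E_m}$, the extension factors through $\Gamma$. This gives (1).

By (2) and proposition \ref{prop:ring}(3), $\cA_R$ is a domain. The map $\theta \circ \sigma$ is multiplicative on $\Gamma'$ after every specialisation, so it is multiplicative by (2). Being continuous, it extends to $\Omega'$.
\end{proof}

\subsection{A uniform torsion criterion}

We can now prove the main result of this section.

\begin{theorem}\label{thm:criterion}
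Let $\Gamma_1$ be an open normal subgroup of $\Gamma$, and $\bH$ a finitely generated right $\Omega$-module. There is an integer $J \ge 1$ such that, for every $Z$-representation $\sigma$ with $\sigma(\Gamma_1) \equiv 1 \bmod p^3$,
\[ \bH \otimes_\Omega \cP_J(\sigma) = 0 \quad \Longrightarrow \quad \Hom_\Omega\big(\bH, \Z_p[[\sigma(\Gamma)]]\big) = 0. \]
\end{theorem}

\begin{proof}
Suppose not. Then for each $m \ge 1$ there is a $Z$-representation $\sigma_m$ with $\sigma_m(\Gamma_1) \equiv 1 \bmod p^3$ and
\begin{equation}\label{eq:bad}
 \bH \otimes_\Omega \cP_m(\sigma_m) = 0, \qquad \Hom_\Omega\big(\bH, \Z_p[[\sigma_m(\Gamma)]]\big) \ne 0.
\end{equation}
Let $q = [\Gamma : \Gamma_1]$. The function $\gamma \mapsto \min(3, \ord(\sigma_m(\gamma) - 1))$ is constant on cosets of $\Gamma_1$, so it takes at most $q$ values. Divide $[2,3]$ into $q+1$ equal intervals. One of these, say $[a,b]$, has no such value in its interior. Then $\sigma_m$ has type $(a, b, \Gamma')$, where $\Gamma' \supseteq \Gamma_1$ is the kernel of $\sigma_m$ modulo $p^b$.

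Only finitely many triples $(a,b,\Gamma')$ can arise in this way, so one of them occurs for all $m$ in an infinite set $\cN$. Choose $s$ as in \eqref{eq:abs}, and enlarge the coefficient fields $E_m$ to contain $E_0$. Apply proposition \ref{prop:family}, and write $\cA = \cA_R$ and $\cA_m = \cA_{\OO_{E_m}}$. The ring $\cA$ is a left and right Noetherian domain, so it has a two-sided skew field of fractions $Q$. The module $\bH$ is generated over $\Omega'$ by finitely many elements $h_j$, and these generate the right $\cA$-module $X = \bH \otimes_{\Omega'} \cA$.

\emph{Suppose first that $X \otimes_\cA Q = 0$.} Then each $h_j \otimes 1$ is killed by some non-zero $P_j \in \cA$. Choose $m \in \cN$ such that all the specialisations $P_{j,m}$ are non-zero. The ring $\Z_p[[\sigma_m(\Gamma)]]$ is free as a right $\Z_p[[\sigma_m(\Gamma')]]$-module. So \eqref{eq:bad} and proposition \ref{prop:faithful} give a non-zero $\Omega'$-linear map $\psi : \bH \to \cA_m$. It extends to an $\cA$-linear map $X \to \cA_m$, whence $\psi(h_j) P_{j,m} = 0$ for all $j$. As $\cA_m$ is a domain, $\psi = 0$, which is a contradiction.

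\emph{Now suppose that $X \otimes_\cA Q \ne 0$.} Take a non-zero linear form on this right $Q$-vector space, and multiply it on the left by a common left denominator of its values on the $h_j \otimes 1$. We obtain a non-zero $\Omega'$-linear map $\psi : \bH \to \cA$. For $m \in \cN$, $h \in \bH$ and a polynomial function $f$ on $Z_{E_m}$, define
\[ \Psi_m(h, f) = \sum_{i=1}^k \psi(h \gamma_i)_m \big( \gamma_i^{-1} f \big) \in \cB_{\OO_{E_m}}[1/p], \]
where $\Gamma$ acts on $f$ through $\sigma_m$. By lemma \ref{lemma:taylor} and continuity, $\psi(h\omega)_m(f) = \psi(h)_m(\omega f)$ for $\omega \in \Omega'$. Hence $\Psi_m$ does not depend on the choice of representatives $\gamma_i$, and so $\Psi_m(h\gamma, f) = \Psi_m(h, \gamma f)$ for $\gamma \in \Gamma$. The same identity holds for elements of $\Omega'$, because $\Gamma'$ is normal. Since $\Omega = \sum_i \gamma_i \Omega'$, the pairing $\Psi_m$ factors through the tensor product over $\Omega$. By \eqref{eq:bad},
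\begin{equation}\label{eq:vanish}
 \Psi_m(h, f) = 0 \quad \text{whenever } \deg f \le m.
\end{equation}

Choose $h \in \bH$ and $m_0 \in \cN$ with $\psi(h)_{m_0} \ne 0$. By proposition \ref{prop:independence} there is a monomial $f$ with $\Psi_{m_0}(h, f) \ne 0$. The elements $\Psi_m(h,f)$ are the specialisations of the single element
\[ \sum_{i=1}^k \psi(h\gamma_i)\big( f \circ \sigma(\gamma_i) \big) \in \cB_R, \]
which is therefore non-zero. By proposition \ref{prop:family}(2), $\Psi_m(h,f) \ne 0$ for all but finitely many $m \in \cN$. This contradicts \eqref{eq:vanish}.
\end{proof}

\section{Automorphic forms and Galois cohomology}
\label{sect:global}

We now fix an imaginary CM field $F$ with maximal totally real subfield $F^+$, an integer $n \ge 3$, a prime $p$, an isomorphism $\Qpb \cong \C$, and a non-zero ideal $\n$ of $\OO_F$. Let $S$ be the set of places of $F^+$ which are infinite, ramify in $F$, or lie below a prime dividing $p\n$. Let $F_S$ be the maximal extension of $F^+$ unramified outside $S$, and write $G_{K,S} = \Gal(F_S/K)$ for $F^+ \subseteq K \subseteq F_S$. We fix a complex conjugation $c \in G_{F^+}$, and write $\varepsilon$ for the cyclotomic character.

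Let $\cF$ be the set of regular algebraic, conjugate self-dual, cuspidal automorphic representations $\pi$ of $\GL_n(\A_F)$ which have a non-zero vector fixed by the principal congruence subgroup of level $\n$, and for which $\rho_\pi$ is strongly irreducible. We use the following properties of $\rho_\pi$. They are the work of many authors; see \cite[theorem 2.1.1]{blggt}, together with \cite{bellaiche-chenevier} for the sign and \cite{caraiani1, caraiani2} for purity.
\begin{enumerate}
\item[(a)] $\rho_\pi$ is unramified outside $S$, and belongs to a regular weakly compatible system which is pure of weight $n-1$.
\item[(b)] There is a non-degenerate \emph{symmetric} pairing with
\[ \langle \rho_\pi(\gamma) x, \rho_\pi(c \gamma c) y \rangle = \varepsilon(\gamma)^{1-n} \langle x, y \rangle \qquad (\gamma \in G_F). \]
The same holds for every complex conjugation and every member of the compatible system.
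\item[(c)] At every finite place, including those above $p$, $\rho_\pi$ is compatible with the local Langlands correspondence, and its Weil--Deligne representation is pure of weight $n-1$.
\end{enumerate}

\subsection{Generic weights}

We begin by determining the image of $\rho_\pi$ when the weight is generic.

\begin{lemma}\label{lemma:big-image}
There is an integer $M_0$, depending only on $n$, such that if $\pi \in \cF$ has $M_0$-generic weight, then the Zariski closure of the image of $\rho_\pi$ contains $\SL_n$. In this case the Lie algebra of $\Gal(F_\pi/F)$ is semisimple of dimension at least $n^2 - 1$.
\end{lemma}

\begin{proof}
Let $H$ be the identity component of the Zariski closure. It acts irreducibly, so it is reductive and is contained in the product of the scalars and its derived group $H'$. A connected reductive subgroup of maximal rank in $\SL_n$ is a Levi subgroup. So if $H' \ne \SL_n$, then $H'$ has rank less than $n-1$. After conjugation, a maximal torus of $H$ then lies in the kernel of a non-trivial character $(m_i)$ of the diagonal torus, with $\sum m_i = 0$. There are only finitely many conjugacy classes of connected semisimple subgroups of $\SL_n$, so we may take $|m_i| \le M_0$ for some $M_0$ depending only on $n$. The $\tau$-Hodge--Tate cocharacter factors through $H$ over $\C_p$. Hence $\sum m_i h_{\tau,i} = 0$ after reordering the $m_i$, and the weight is not $M_0$-generic.

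Now suppose $H' = \SL_n$. The Lie algebra of $\Gal(F_\pi/F)$ is a non-zero $\Q_p$-subalgebra of $\mathfrak{pgl}_n(\Qpb)$. Its $\Qpb$-span is normalised by a Zariski-dense subgroup, so it is the whole of $\mathfrak{pgl}_n(\Qpb)$. An abelian ideal would span an abelian ideal of $\mathfrak{pgl}_n(\Qpb)$, and so is zero.
\end{proof}

\subsection{Analytic automorphic forms}
\label{ssect:analytic-forms}

We next transfer the whole of $\cF$ to one definite unitary group. Write $F = F^+(\sqrt{\beta})$, and choose a totally positive $\alpha \in F^+$ such that $\alpha/\beta$ is a square at every finite place in $S$. Let $L^+/F^+$ be a totally real multiquadratic extension containing $\sqrt{\alpha}$, with $4 \mid [L^+ : \Q]$, and put $L = FL^+$. Then $L/L^+$ is unramified at all finite places, and split at the finite places above $S$. There is a unitary group $G$ in $n$ variables for $L/L^+$ which is compact at infinity and quasi-split at all finite places.

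For $\pi \in \cF$, the soluble base change $\pi_L$ is cuspidal, since $\rho_\pi|_{G_L}$ is irreducible. It is unramified at all places which are inert over $L^+$. By Labesse's descent theorem \cite[th\'eor\`eme 5.4]{labesse} there is an automorphic representation $\pi_G$ of $G$ which agrees with $\pi_L$ at the split finite places, and has a vector fixed by a chosen hyperspecial subgroup at each inert place.

At a finite place above $S$, the local components of the $\pi \in \cF$ lie in finitely many Bernstein components. So they have finitely many inertial types, and the same is true of their base changes. We may therefore fix a compact open subgroup $U = U^p U_p$ of the finite adelic group $G(\A_f)$, hyperspecial away from $S$, such that $\pi_G^U \ne 0$ for \emph{all} $\pi \in \cF$. We may assume that
\[ U_p = 1 + p^j M_n(\OO_{L^+} \otimes \Z_p) \quad \text{for some } j \ge 1. \]

Use the coordinates of $(u-1)/p^j$, in a $\Z_p$-basis of $M_n(\OO_{L^+} \otimes \Z_p)$, as coordinates on $U_p$. Let $\cC$ be the ring of functions on $U_p$ given by restricted power series over $\Z_p$ in these coordinates. Left translation by $1 + p^j Y$ is the substitution $X \mapsto Y + X + p^j YX$. So it preserves $\cC$, and the subgroup $U_p' = 1 + p^{j+3} M_n(\OO_{L^+} \otimes \Z_p)$ acts trivially on $\cC/p^3$.

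\begin{definition}
Let $\cM$ be the module of functions $f : G(L^+) \backslash G(\A_f) / U^p \to \Z_p$ such that $u \mapsto f(gu)$ lies in $\cC$ for every $g \in G(\A_f)$. Let $\TT$ be the polynomial algebra over $\Z_p$ on the standard Hecke operators $T_w^{(1)}, \dots, T_w^{(n)}$, where $w$ runs over the places of $L$ which are split over $L^+$ and do not lie above $S$.
\end{definition}

Thus $\cM$ is the module of automorphic forms with values in $\cC$, in the sense of \cite[\S 3.3]{loeffler}.

\begin{lemma}\label{lemma:finite-ring}
The algebra $\TT$ preserves $\cM$, and its image in $\End(\cM/p^3)$ is finite.
\end{lemma}

\begin{proof}
Let $g_1, \dots, g_h$ represent the finite set $G(L^+) \backslash G(\A_f)/U$. The functions $u \mapsto f(g_i u)$ identify $\cM$ with a $p$-saturated submodule of $\cC^h$. A Hecke operator away from $p$ has the form $(Tf)(g) = \sum_x f(gx)$, for finitely many $x$ with trivial $p$-component. Write $g_i x \in G(L^+)\, g_{i'} u' U^p$ with $u' \in U_p$. Then $f(g_i u x) = f(g_{i'} u' u)$ for $u \in U_p$. So every element of $\TT$ acts as the restriction of an $h \times h$ matrix over $\Z_p[U_p]$, acting by left translations. Its action on $\cM/p^3 \subseteq (\cC/p^3)^h$ is determined by the image of this matrix in the finite ring $M_h\big((\Z/p^3)[U_p/U_p']\big)$.
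\end{proof}

For $\pi \in \cF$, let $\lambda_\pi : \TT \to \Qpb$ be the system of eigenvalues of $\pi_G$. The characteristic polynomial of a geometric Frobenius element $\rho_\pi(\Frob_w)$ is
\begin{equation}\label{eq:hecke-poly}
 X^n + \sum_{i=1}^n (-1)^i q_w^{i(i-1)/2} \lambda_\pi(T_w^{(i)}) X^{n-i},
\end{equation}
where $q_w$ is the order of the residue field at $w$.

\begin{lemma}\label{lemma:all-weights}
For every $\pi \in \cF$, of any weight, there is a non-zero eigenvector with eigenvalues $\lambda_\pi$ in $\cM \otimes_{\Z_p} \OO_E$, for some $E$.
\end{lemma}

\begin{proof}
By the usual description of automorphic forms on a group which is compact at infinity (\cite[\S 8]{gross}, \cite[\S 3.8]{loeffler}), there are an algebraic representation $\xi$ of $\Res_{L^+/\Q} G$ over some $E$, and a non-zero function
\[ \phi : G(L^+) \backslash G(\A_f) / U^p \to \xi, \qquad \phi(gu) = u^{-1} \phi(g) \quad (u \in U_p), \]
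with eigenvalues $\lambda_\pi$. The matrix coefficients of $u \mapsto \xi(u^{-1})$ are polynomials in our coordinates and in the inverses of the conjugates of $\det u$. These conjugates lie in $1 + p\,\cC \otimes \OO_E$, so the matrix coefficients lie in $\cC \otimes E$. Composing $\phi$ with a suitable linear form on $\xi$ gives the required eigenvector.
\end{proof}

\subsection{A uniform congruence}

\begin{proposition}\label{prop:congruence}
There is an open normal subgroup $G_1$ of $G_{F^+,S}$, contained in $G_{F,S}$, which acts trivially on $T/p^3 T$ for every $\pi \in \cF$ and every $G_F$-stable $\OO_E$-lattice $T$ in $\rho_\pi$.
\end{proposition}

\begin{proof}
Let $C$ be the order of the finite ring in lemma \ref{lemma:finite-ring}. Scale the eigenvector of lemma \ref{lemma:all-weights} so that it is not divisible by a uniformiser of $\OO_E$. We see that $\lambda_\pi$ takes values in $\OO_E$, and that any operator killing $\cM/p^3$ has eigenvalue in $p^3 \OO_E$. So the image $B$ of $\lambda_\pi(\TT)$ in $\OO_E/p^3$ is a ring of order at most $C$.

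The places $w$ in \eqref{eq:hecke-poly} have density one. By the Chebotarev density theorem, for every $\gamma \in G_L$ the characteristic polynomial of $\rho_\pi(\gamma)$ reduces modulo $p^3$ to a polynomial $P \in B[X]$. Its constant term is a unit of $\OO_E/p^3$, and hence of the finite subring $B$. Thus $X$ is a unit in the ring $B[X]/(P)$, which has order at most $C^n$. By the Cayley--Hamilton theorem, $\gamma^{(C^n)!}$ acts trivially on $T/p^3$. It follows that the image of $G_F$ in $\GL(T/p^3)$ has exponent dividing
\[ \kappa = [L:F] \cdot (C^n)!, \]
a number which is independent of $\pi$ and $T$.

In particular, all eigenvalues of the semisimplified residual representation $\overline\rho_\pi$ are $\kappa$-th roots of unity. So $\overline\rho_\pi$ can be defined over a fixed finite field \cite[lemme 6.13]{deligne-serre}, and its image has bounded order. By the Hermite--Minkowski theorem there is an open subgroup $G_0$ of $G_{F,S}$ on which every $\overline\rho_\pi$ is trivial. Then every $\rho_\pi(G_0)$ is a pro-$p$ group.

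The maximal pro-$p$ quotient of $G_0$ is topologically finitely generated, again by Hermite--Minkowski. By a theorem of Zelmanov \cite{zelmanov}, a topologically finitely generated pro-$p$ group of finite exponent is finite. So the maximal pro-$p$ quotient of $G_0$ of exponent dividing $\kappa$ is finite. We take $G_1$ to be any open normal subgroup of $G_{F^+,S}$ contained in the kernel of this quotient.
\end{proof}

\subsection{Symmetric powers}

We recall the two theorems which supply our vanishing result. The terminology is that of \cite[\S\S 2.1, 5.1]{blggt}.

\begin{theorem}[{\cite[theorem 2.1]{patrikis-taylor}}]\label{thm:PT}
Let $\mathcal{R}$ be a pure, regular, totally odd, polarized weakly compatible system of representations of $G_F$. Then $\mathcal{R}$ is a direct sum of weakly compatible systems $\mathcal{R}_i$, and there is a finite CM extension $F'/F$ such that each $\mathcal{R}_i|_{G_{F'}}$ is attached to a regular algebraic, polarizable, cuspidal automorphic representation.
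\end{theorem}

Let $r$ be a representation of $G_F$ with a pairing as in (b), for some multiplier, and write $X^\dagger$ for the adjoint of $X \in \End(r)$. The conjugation action of $G_F$ on $\End(r)$ extends to $G_{F^+}$, with $c$ acting by $X \mapsto -X^\dagger$. This extension is denoted by $\ad r$.

\begin{theorem}[{\cite{thorne}}]\label{thm:thorne}
Let $F'$ be a CM field, and let $r$ be the $p$-adic Galois representation attached to a regular algebraic, polarizable, cuspidal automorphic representation of $\GL_m(\A_{F'})$. If $r$ is irreducible on $G_{F'(\mu_{p^\infty})}$, then $H^1_f(F'^+, \ad r) = 0$.
\end{theorem}

\begin{proposition}\label{prop:H2}
Let $J \ge 1$, and suppose that $\pi \in \cF$ has $\max(J, M_0)$-generic weight. Then $H^2(G_{F^+,S}, \ad \Sym^J \rho_\pi) = 0$.
\end{proposition}

\begin{proof}
Put $r = \Sym^J \rho_\pi$, $m = \dim r$ and $W = \ad r$. By (a) and (b), $r$ belongs to a pure, totally odd, polarized weakly compatible system. Its $\tau$-Hodge--Tate numbers are the sums $\sum \alpha_i h_{\tau,i}$ with $\alpha_i \ge 0$ and $\sum \alpha_i = J$. These are distinct because the weight is $J$-generic, so the system is regular.

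By lemma \ref{lemma:big-image}, $r$ is irreducible on the commutator subgroup of every open subgroup of $G_F$. Hence there is only one summand in theorem \ref{thm:PT}, and theorem \ref{thm:thorne} applies to $r|_{G_{F'}}$. Restriction to an open subgroup is injective on cohomology in characteristic zero, so $H^1_f(F^+, W) = 0$.

The trace form identifies $W$ with its dual. The Euler characteristic formula for Bloch--Kato Selmer groups \cite[\S II.2.2]{fpr} reads
\begin{multline*}
 h^1_f(F^+, W) - h^1_f(F^+, W(1)) = h^0(F^+, W) - h^0(F^+, W(1)) \\
 + \sum_{v \mid p} \dim \big( D_{\mathrm{dR}, v}(W)/\mathrm{Fil}^0 \big) - \sum_{v \mid \infty} h^0(F^+_v, W).
\end{multline*}
The first $h^0$ vanishes because $c$ acts on the scalars by $-1$, and the second by purity. By regularity, the sum over $v \mid p$ is $[F^+:\Q]\, m(m-1)/2$. The sum over $v \mid \infty$ has the same value, because the pairings are symmetric. So $H^1_f(F^+, W(1)) = 0$.

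By Poitou--Tate duality, the kernel of the map
\[ H^2(G_{F^+,S}, W) \to \bigoplus_{v \in S,\ v \nmid \infty} H^2(F^+_v, W) \]
is dual to a subspace of $H^1_f(F^+, W(1))$, and so is zero. The local terms are dual to $H^0(F_v^+, W(1))$. By (c), the Weil--Deligne representation of $W(1)$ at a place of $F$ above $v$ is pure of weight $-2$. So the kernel of its monodromy operator has Frobenius weights at most $-2$, and there is no non-zero invariant vector. The local terms therefore vanish too.
\end{proof}

\subsection{The Iwasawa module}

Let $G_1$ be as in proposition \ref{prop:congruence}. Let $\Gamma_1$ be its maximal pro-$p$ quotient, and let $\Gamma$ be the quotient of $G_{F^+,S}$ by the kernel of $G_1 \to \Gamma_1$. Then $\Gamma$ is topologically finitely generated, and $\Gamma_1$ is an open normal pro-$p$ subgroup. In particular, the Jacobson radical of $\Omega = \Z_p[[\Gamma]]$ is open. For a $\Gamma$-module $Y$ we put
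\[ \sH(Y) = H^2(G_{F,S}, Y) \big/ (1 + c) H^2(G_{F,S}, Y). \]

\begin{lemma}\label{lemma:module}
There is a finitely generated right $\Omega$-module $\bH$ with a functorial isomorphism $\sH(Y) \cong \bH \otimes_\Omega Y$. Here $Y$ may be any continuous representation of $\Gamma$ on a finitely generated $\Z_p$-module, a finite-dimensional $\Q_p$-vector space, or a discrete torsion $\Z_p$-module.
\end{lemma}

\begin{proof}
As $F$ is totally imaginary, $G_{F,S}$ has $p$-cohomological dimension at most $2$, and finite modules of $p$-power order have finite cohomology \cite[\S 8.3]{nsw}. So on finite modules $\sH$ is right exact and takes finite values. If $I$ is an open two-sided ideal of $\Omega$ and $Y$ is a finite $\Omega/I$-module, a presentation of $Y$ shows that the natural map $\sH(\Omega/I) \otimes_\Omega Y \to \sH(Y)$ is an isomorphism.

Put $\bH = \varprojlim_I \sH(\Omega/I)$. By Nakayama's lemma and compactness, lifts of generators of $\sH(\Omega/\mathrm{rad}\,\Omega)$ generate $\bH$. Then $\bH I$ is closed, and $\bH/\bH I = \sH(\Omega/I)$. This proves the lemma for finite $Y$. The other cases follow by taking inverse limits, inverting $p$, and taking direct limits.
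\end{proof}

Let $K$ be a finite extension of $F$ corresponding to an open subgroup $\Gamma_K$ of $\Gamma$, and let $A$ be $\Z_p$ or $\Q_p/\Z_p$. As a $G_F$-module, $\mathrm{Maps}(\Gamma/\Gamma_K, A)$ is the direct sum of the module induced from $G_K$ and its translate by $c$. So Shapiro's lemma gives
\begin{equation}\label{eq:shapiro}
 H^2(G_{K,S}, A) \cong \sH\big(\mathrm{Maps}(\Gamma/\Gamma_K, A)\big) \cong \bH \otimes_\Omega \mathrm{Maps}(\Gamma/\Gamma_K, A).
\end{equation}

\begin{corollary}\label{cor:dual}
Let $\cG = \Gal(K_\infty/F^+)$ be a quotient of $\Gamma$, with $K_\infty \supseteq F$. The Pontryagin dual of $H^2(G_{K_\infty,S}, \Q_p/\Z_p)$ is $\Hom_\Omega(\bH, \Z_p[[\cG]])$.
\end{corollary}

\begin{proof}
Pass to the direct limit in \eqref{eq:shapiro} over $K \subseteq K_\infty$. We find that the cohomology group is $\bH \otimes_\Omega Y$, where $Y$ is the module of locally constant functions $\cG \to \Q_p/\Z_p$. The dual of $Y$ is the right $\Omega$-module $\Z_p[[\cG]]$, and the result follows by adjunction.
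\end{proof}

\subsection{Rank one idempotents}

We shall apply \S \ref{sect:local} with $\A^N$ the space of $n \times n$ matrices, and $Z$ the closed subscheme of idempotents of rank one. This is the scheme of pairs consisting of a line and a complementary hyperplane. So it is open in a product of two projective spaces, and is smooth over $\Z_p$ with geometrically irreducible fibres. It contains the matrices $e_{ii}$ and $e_{ii} + e_{ij}$ for $i \ne j$, so its special fibre lies in no linear hyperplane.

\begin{proposition}\label{prop:sigma}
For each $\pi \in \cF$ there is a $Z$-representation $\sigma_\pi$ of $\Gamma$ such that:
\begin{enumerate}
\item $\sigma_\pi(\Gamma_1) \equiv 1 \bmod p^3$;
\item the fixed field of the kernel of $\sigma_\pi$ is $F_\pi$;
\item for every $J \ge 1$, the space $\bH \otimes_\Omega \cP_J(\sigma_\pi)$ is a quotient of $H^2(G_{F^+,S}, \ad \Sym^J \rho_\pi)$, formed with coefficients in $E$.
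\end{enumerate}
\end{proposition}

\begin{proof}
We first find a stable lattice which is self-dual for the pairing in (b). Let $T_0$ be any stable $\OO_E$-lattice. Its dual $T_0^*$ is also stable. Choose a basis $(x_i)$ of $T_0$ such that $(\mu_i x_i)$ is a basis of $T_0^*$, and enlarge $E$ so that the $\mu_i$ are squares. The lattice
\[ T = \sum_{\mu \in E^\times} \big( \mu T_0 \cap \mu^{-1} T_0^* \big) \]
is stable, and has basis $(\sqrt{\mu_i}\, x_i)$. Its dual is $\bigcap_\mu (\mu^{-1} T_0^* + \mu T_0)$, which has the same basis. So $T$ is self-dual.

Identify $\End(T)$ with $M_n(\OO_E)$. Let $G_F$ act on it by conjugation, and let $c$ act by $X \mapsto X^\dagger$. By (b) this defines a representation $\sigma_\pi$ of $G_{F^+,S}$, and it preserves $Z_{\OO_E}$. By proposition \ref{prop:congruence} we have $\sigma_\pi(G_1) \equiv 1 \bmod p^3$. So $\sigma_\pi(G_1)$ is pro-$p$, $\sigma_\pi$ factors through $\Gamma$, and (1) holds. The elements outside $G_F$ act by anti-automorphisms of the matrix algebra, and hence non-trivially. This gives (2).

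Let $V$ be $\End(\Sym^J \rho_\pi)$, with $c$ acting by $X \mapsto X^\dagger$. Thus $V$ is the twist of $\ad \Sym^J \rho_\pi$ by the quadratic character of $F/F^+$, and
\[ \bH \otimes_\Omega V \cong \sH(V) \cong H^2(G_{F^+,S}, \ad \Sym^J \rho_\pi). \]
For $X \in V$, define a function on $Z_E$ by
\[ f_X(y) = \tr\big( X \cdot \Sym^J(y) \big). \]
The map $X \mapsto f_X$ from $V$ to $\cP_J(\sigma_\pi)$ commutes with $G_F$. It also commutes with $c$, since $\Sym^J(y^\dagger) = \Sym^J(y)^\dagger$.

To prove (3), it remains to see that this map is surjective. As $\tr y = 1$ on $Z$, the space $\cP_J(\sigma_\pi)$ is spanned by the monomials of degree exactly $J$. Write the entries of a rank one matrix $y$ as $y_{ij} = v_i w_j$. Such a monomial is then $v^\alpha w^\beta$ with $|\alpha| = |\beta| = J$. This is a non-zero rational multiple of a matrix entry of $\Sym^J(y)$, as required.
\end{proof}

\subsection{The weak Leopoldt conjecture}

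\begin{theorem}\label{thm:main}
There is an integer $M$ such that, for every $\pi \in \cF$ of $M$-generic weight, the group $\Gal(F_\pi/F)$ is Zariski dense in $\PGL_n$ and has semisimple Lie algebra, and
\[ H^2(\Gal(F_S/F_\pi), \Q_p/\Z_p) = 0. \]
\end{theorem}

\begin{proof}
The data $Z$, $\Gamma$, $\Gamma_1$ and $\bH$ do not depend on $\pi$. Let $J$ be the integer attached to them by theorem \ref{thm:criterion}, and put $M = \max(J, M_0)$. The assertions about the Galois group are lemma \ref{lemma:big-image}. By propositions \ref{prop:H2} and \ref{prop:sigma}(3) we have $\bH \otimes_\Omega \cP_J(\sigma_\pi) = 0$. By proposition \ref{prop:sigma}(1), theorem \ref{thm:criterion} applies to $\sigma_\pi$. In view of proposition \ref{prop:sigma}(2), it gives
\[ \Hom_\Omega\big(\bH, \Z_p[[\Gal(F_\pi/F^+)]]\big) = 0. \]
We conclude by corollary \ref{cor:dual}.
\end{proof}

\begin{corollary}\label{cor:defect}
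Let $\pi$ be as in theorem \ref{thm:main}. Let $\cG_0$ be a uniform open subgroup of $\Gal(F_\pi/F)$, of dimension $d$, and let $F_k$ be the fixed field of $\cG_k = \cG_0^{p^k}$. Then
\[ \delta(F_k) = O\big([F_k:\Q]^{1 - 1/d}\big) \quad \text{as } k \to \infty. \]
\end{corollary}

\begin{proof}
Let $\cG = \Gal(F_\pi/F^+)$ and $X = \bH \otimes_\Omega \Z_p[[\cG]]$. This is a finitely generated module over the Noetherian domain $\Z_p[[\cG_0]]$. If it were not torsion, there would be a non-zero linear map $\psi : X \to \Z_p[[\cG_0]]$. Then
\[ h \mapsto \sum_{g \in \cG/\cG_0} \psi(h \otimes g)\, g^{-1} \]
would be a non-zero element of $\Hom_\Omega(\bH, \Z_p[[\cG]])$, contrary to what we have just proved. So $X$ is torsion.

By a theorem of Harris (\cite{harris}; see also \cite[theorem 2.1]{blls}), the coinvariants $X_{\cG_k}$ of a finitely generated torsion module have $\Z_p$-rank $O(p^{k(d-1)})$. By \eqref{eq:shapiro}, $X_{\cG_k} \cong H^2(G_{F_k,S}, \Z_p)$, and the rank of this group is $\delta(F_k)$ \cite[\S 10.3]{nsw}. Since $[F_k : F_0] = p^{kd}$, the result follows.
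\end{proof}

\section{Examples}
\label{sect:examples}

We finish by exhibiting representations to which theorem \ref{thm:main} applies, and by showing that theorem \ref{thm:criterion} cannot be made more uniform in two obvious ways.

\subsection{Forms with a Steinberg place}

Suppose that $\pi$ is a twist of the Steinberg representation at a place not dividing $p$. By (c), the image under $\rho_\pi$ of any open subgroup of $G_F$ contains a regular unipotent element. As $\rho_\pi$ is semisimple, it is strongly irreducible.

Such $\pi$ exist at a fixed level with arbitrarily generic weight. Suppose that $F/F^+$ is unramified at all finite places and that $4 \mid [F^+:\Q]$; one may take $F = \Q(\zeta_{15})$. Let $G$ be a unitary group over $F^+$ as in \S \ref{ssect:analytic-forms}, and let $v \nmid p$ be a split place. Fix a level away from $v$ which is hyperspecial at the inert places, and sufficiently small at one other split place.

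For an irreducible algebraic representation $\xi$, form the alternating sum, over the parahoric subgroups at $v$ containing a given Iwahori subgroup, of the dimensions of the spaces of forms of weight $\xi$. This sum is a non-zero multiple of $\dim \xi$, and only characters and twists of the Steinberg representation at $v$ contribute to it \cite[\S 2]{kottwitz}. If $\dim \xi > 1$, characters are excluded by strong approximation. Base change \cite[corollaire 5.3]{labesse} then gives a cuspidal $\pi$ of weight $\xi$, with a Steinberg place, whose level is independent of $\xi$. So theorem \ref{thm:main} applies to infinitely many $\pi$, for every $n \ge 3$ and every $p$.

\subsection{The case $n = 3$}

Put $x = h_{\tau,1} - h_{\tau,2}$ and $y = h_{\tau,2} - h_{\tau,3}$. The integer relations $\sum m_i h_{\tau,i} = 0$ with $\sum m_i = 0$ are the multiples of $(y, -x-y, x)/\gcd(x,y)$. So the weight is $M$-generic if and only if
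\[ \frac{x+y}{\gcd(x,y)} > M \]
for every $\tau$. At each embedding this excludes only finitely many values of the ratio $x/y$. For example, it allows $x = 1$ and any $y \ge M$.

\subsection{Limits of the torsion criterion}

The congruence in theorem \ref{thm:criterion} cannot be dropped. Take $Z = \A^1$, $\Gamma = \Z_p$ with generator $\gamma$, and $\bH = \Omega/(1 + \gamma + \dots + \gamma^{p-1})$. Let $\sigma$ be a character of order $p^m$, with $m \ge 1$. Then $\bH \otimes_\Omega \cP_J(\sigma) = 0$ for all $J < p^{m-1}$, but $\bH$ embeds in $\Z_p[\sigma(\Gamma)]$. This is why proposition \ref{prop:congruence} is needed.

Nor can $J$ be chosen independently of $\bH$, by the phenomenon noted in \cite{balister-howson}. Let $\Gamma$ be an open subgroup of $\SL_2(\Z_p)$ which is trivial modulo $p^3$, and let $\sigma$ be its standard action on $Z = \A^2$. Given $J$, let $\bH$ be the annihilator of $\cP_J(\sigma)$ in the Noetherian ring $\Omega$. Finite-dimensional $p$-adic representations of $\Gamma$ are semisimple, so
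\[ \bH \otimes_\Omega \cP_J(\sigma) = \mathrm{Tor}_1^\Omega\big(\Omega/\bH, \cP_J(\sigma)\big) = 0. \]
But $\bH$ is a non-zero submodule of $\Omega$. So a value of $M$ independent of the level cannot come from the criterion alone.

\end{document}
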